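# Kollár's question on factoring birational morphisms of smooth threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár asked whether every birational morphism between smooth projective threefolds is a composite of smooth blow-downs and flops. We show that the answer is no. Over every smooth projective threefold there is a counterexample of relative Picard number three, the smallest possible value. We also show that the answer becomes yes after blowing up the source. Hence Hironaka's strong factorization conjecture holds in dimension three up to Atiyah flops.

## 1. Introduction

We work over $\mathbb C$. A *smooth blow-down* is the blow-up morphism of a point or a smooth irreducible curve in a smooth threefold. An *Atiyah flop* is the flop of finitely many disjoint smooth rational curves with normal bundle $\mathcal O(-1)^{\oplus2}$.

A birational morphism of smooth surfaces is a composite of blow-downs. This fails for threefolds, and in 2008 Kollár asked whether flops account for the failure (see [Xie, §1]).

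**Question (Kollár).** *Is every birational morphism $f\colon X\to Y$ between smooth projective threefolds a composite of smooth blow-downs and flops?*

### Previous results

The answer is yes in the following cases:

- $\rho(X/Y)=1$, by Mori's classification of extremal contractions;
- $\rho(X/Y)=2$, by C. Jiang (2025; see [Xie, §1]);
- $f$ is toric, by L. Xie [Xie].

Xie (October 2026) records the general case as open, with the known examples supporting a positive answer.

Factorizations exist if more operations are allowed. Weak factorization [AKMW] uses blow-ups and blow-downs in arbitrary order. Chen and Hacon [CH] factor flips and divisorial contractions to curves through singular terminal threefolds. H.-K. Chen [Che] uses smooth blow-downs and "P-flops", which are maps between resolutions induced by flops of singular threefolds.

### New results

For a bimeromorphic morphism $W\to X$ of complex manifolds, let $K_{W/X}$ be the Jacobian divisor. It is effective, and its support is the exceptional locus. A bimeromorphic map $X\dashrightarrow X'$ of compact manifolds is *crepant* if $K_{W/X}=K_{W/X'}$ on a common resolution $W$. Flops are crepant. Crepant maps are isomorphisms in codimension one.

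**Theorem A.** *Let $Y$ be a smooth projective threefold and let $n\ge1$. There is a smooth projective threefold $X$ with a birational morphism $f\colon X\to Y$ that has exactly $2n+1$ exceptional divisors and the following property. Suppose $f$ is written as*
$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m=Y,$$
*where the $X_i$ are compact complex manifolds and each step is a crepant map or a bimeromorphic morphism. Then a single step contracts all $2n+1$ divisors.*

*In particular, $f$ is not a composite of smooth blow-downs and flops.*

The $X_i$ need not be projective and need not map to $Y$. The case $n=1$ answers Kollár's question negatively with $\rho(X/Y)=3$, which is optimal by Jiang's theorem. Larger $n$ shows that the statement cannot be repaired by also allowing all morphisms of bounded relative Picard number between smooth threefolds.

**Theorem B.** *Let $X\dashrightarrow Y$ be a birational map of smooth projective threefolds. There is a composite of smooth blow-ups $\widetilde X\to X$ such that the induced map $\widetilde X\dashrightarrow Y$ is a composite of smooth blow-downs and Atiyah flops. All intermediate varieties are smooth, projective, and map to $Y$.*

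Hironaka's strong factorization conjecture is the same statement without the flops. We do not prove that conjecture.

### Method

Chen and Hacon study a $K$-negative curve through a point of index $r>1$ by extracting a divisor of discrepancy $1/r$. They show that this can be done keeping the curve $K$-nonpositive. They then play the two-ray game, which may begin with a flop, and induct on the depth of the singularities.

This procedure passes to smooth models when the flopping curves avoid the remaining singular points. That is automatic for toroidal varieties, and together with Cutkosky's toroidalization it gives Theorem B.

For Theorem A we make the procedure fail. We find a contraction whose Chen–Hacon flopping curve passes through a Gorenstein singular point. Resolving that point makes the curve $K$-positive, and then no smooth move is available.

The idea of lifting a minimal model program to canonical resolutions is taken from [Che] and [Xie]. The equations in §2 use the unprojection format of Prokhorov–Reid [PR] and Ducat [Duc]. We use the threefold minimal model program as in [KM].

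## 2. The local model

Let $\Gamma_0=\{(t^3,t^5,t^7)\}\subset\mathbb C^3$. Its ideal is generated by the $2\times2$ minors of
$$M_0=\begin{pmatrix}x&y&z\\ y&z&x^3\end{pmatrix}.$$
(This is well known, and also follows from the proof of Lemma 3.1.)

Let $\xi,\eta,\zeta,\kappa$ be coordinates on $\mathbb P(1,1,1,2)$. Define $Z_0\subset\mathbb C^3\times\mathbb P(1,1,1,2)$ by
$$x\xi+y\eta+z\zeta=0,\qquad y\xi+z\eta+x^3\zeta=0,\tag{1}$$
$$x\kappa=\eta^2-\xi\zeta,\qquad y\kappa=x^2\zeta^2-\xi\eta,\qquad z\kappa=\xi^2-x^2\eta\zeta.\tag{2}$$
Let $g\colon Z_0\to\mathbb C^3$ be the projection.

**Lemma 2.1.**

(a) *$Z_0$ is a normal irreducible threefold with exactly two singular points. One is a point $P$ of type $\frac12(1,1,1)$. The other is a point $Q$ with equation $u\kappa=x^2-\eta^3$.*

(b) *The reduced fibre $g^{-1}(0)$ is a smooth rational curve $C$ through $P$ and $Q$.*

(c) *Over $\mathbb C^3\setminus\{0\}$, the map $g$ is the blow-up of $\Gamma_0$.*

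(d) *Let $E_0$ be the exceptional prime divisor. Then $-2E_0$ is Cartier and $g$-ample, $C\subset E_0$, and $K_{Z_0}\cdot C=-\frac12$.*

*Proof.* Put $r_1=(\xi,\eta,\zeta)$ and $r_2=(x^2\zeta,\xi,\eta)$. Equations (1) say that $r_1$ and $r_2$ are orthogonal to $(x,y,z)$. Equations (2) say that $\kappa\,(x,y,z)=r_1\times r_2$.

If $\zeta=\kappa=0$, then (2) gives $\eta=\xi=0$, which is impossible. So the charts $\kappa\ne0$ and $\zeta\ne0$ cover $Z_0$.

*The chart $\kappa=1$.* Equations (2) express $x$, and then $y$ and $z$, as polynomials in $\xi,\eta,\zeta$. Equations (1) follow from them. This chart is therefore $\mathbb C^3_{\xi,\eta,\zeta}/\{\pm1\}$. Let $P$ be its origin.

*The chart $\zeta=1$.* The first equations of (2) and (1) give
$$\xi=\eta^2-x\kappa,\qquad z=-x\xi-y\eta.$$
Put $u=y-x\eta$ and $\Phi=u\kappa-x^2+\eta^3$. Substitution gives
$$y\kappa-x^2+\xi\eta=\Phi,\qquad y\xi+z\eta+x^3=-x\Phi,\qquad z\kappa-\xi^2+x^2\eta=-\eta\Phi.$$
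This chart is therefore the hypersurface $\Phi=0$ in $\mathbb C^4_{u,\kappa,x,\eta}$. Its only singular point is the origin $Q$.

The two charts are normal and irreducible, and they overlap. This proves (a).

At $x=y=z=0$, equations (2) give $\xi=\eta=0$. So $C$ is the image of the $\zeta$-axis in the first chart and the $\kappa$-axis in the second. This proves (b).

If $(x,y,z)\ne0$, then (1) implies that $r_1\times r_2$ is a multiple of $(x,y,z)$. Hence (2) determines $\kappa$ uniquely, and $r_1\neq0$. Over $\mathbb C^3\setminus\{0\}$, the variety $Z_0$ thus maps bijectively to the subvariety of $(\mathbb C^3\setminus\{0\})\times\mathbb P^2$ defined by (1). The rows of $M_0$ generate the syzygies of the three minors, and $\Gamma_0$ is smooth away from $0$. So this subvariety is the blow-up of $\Gamma_0$, with $\mathcal O(1)=\mathcal O(-E_0)$. It is smooth, so the bijection is an isomorphism. This proves (c).

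Since $C$ has codimension two, the identities $\mathcal O(2)\cong\mathcal O(-2E_0)$ and $K_{Z_0}\sim E_0$ extend to all of $Z_0$. The section $\kappa$ of $\mathcal O(2)$ vanishes on $C$ only at $Q$, and there to order one. Hence $K_{Z_0}\cdot C=E_0\cdot C=-\frac12$. In particular $C\subset E_0$. ∎

Let $\sigma\colon \widehat Z_0\to Z_0$ be the blow-up of $P$ and $Q$. Let $F$ and $G$ be the exceptional divisors over $P$ and $Q$, and let $\widehat C$ be the strict transform of $C$.

**Lemma 2.2.** *The threefold $\widehat Z_0$ is smooth. Its fibre over $0$ is $F\cup\widehat C\cup G$, where $F\cong\mathbb P^2$ and $G$ is a quadric cone. The curve $\widehat C$ meets both $F$ and $G$. The canonical class is negative on every curve in $F$ or $G$, and*
$$K_{\widehat Z_0}\cdot\widehat C=1.$$

*Proof.* The blow-up of $\frac12(1,1,1)$ is smooth. It has $F\cong\mathbb P^2$, normal bundle $\mathcal O(-2)$, and discrepancy $\frac12$.

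Over $Q$ we get $G=\{u\kappa=x^2\}\subset\mathbb P^3$, with normal bundle $\mathcal O(-1)$ and discrepancy $1$. The threefold is smooth at the smooth points of the Cartier divisor $G$. At the vertex of $G$ it has equation $u'\kappa'=x'^2-\eta$, so it is smooth there too.

Thus $K_{\widehat Z_0}=\sigma^*K_{Z_0}+\frac12F+G$, and this class restricts to $\mathcal O(-1)$ on both $F$ and $G$. The curve $C$ is a coordinate axis in both charts, so $F\cdot\widehat C=G\cdot\widehat C=1$. Therefore
$$K_{\widehat Z_0}\cdot\widehat C=-\tfrac12+\tfrac12+1=1.\qquad∎\tag{3}$$

The first two terms of (3) are the Chen–Hacon computation: after blowing up $P$, the curve $C$ becomes a flopping curve. The third term comes from the Gorenstein point $Q$, which their depth does not count.

## 3. The global example

**Lemma 3.1.** *Let $p_1,\dots,p_n$ be distinct points of a smooth projective threefold $Y$. There is an irreducible curve $\Gamma\subset Y$ of positive geometric genus that is smooth outside the $p_i$, such that each germ $(Y,\Gamma,p_i)$ is analytically isomorphic to $(\mathbb C^3,\Gamma_0,0)$.*

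*Proof.* Let $L$ be ample and let $d\gg0$. At each $p_i$, fix local coordinates and a trivialization of $L$. Choose a general $2\times3$ matrix $M$ of sections of $L^d$ that is congruent to $M_0$ modulo $\mathfrak m_{p_i}^4$ at each $p_i$. Let $\Gamma$ be the scheme defined by its $2\times 2$ minors.

The sections of $L^d$ vanishing to order four at all the $p_i$ generate $L^d$ elsewhere. By generic smoothness, $\Gamma$ is smooth of pure dimension one outside the $p_i$.

*The germ at $p_i$.* Take the first row of $M$ as local coordinates $x,y,z$. The second row is then
$$(y+\varepsilon_1,\ z+\varepsilon_2,\ x^3+\varepsilon_3),\qquad\varepsilon_j\in\mathfrak m^4.$$
Modulo $x$, the minors generate $(y,z)^2$, which has colength three. So $\Gamma$ has dimension one at $p_i$. It is Cohen–Macaulay by the Hilbert–Burch theorem, and it has degree three over the $x$-line.

We look for points where the second row is $\lambda$ times the first. Substitute $y=xy_1$ and $z=xz_1$ and divide by $x$. The equations become
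$$\lambda=y_1+x^3e_1,\qquad \lambda y_1=z_1+x^3e_2,\qquad \lambda z_1=x^2+x^3e_3,$$
with $e_j$ holomorphic. The first two equations give $y_1\equiv\lambda$ and $z_1\equiv\lambda^2$ modulo $x^3$. The third then has the form $\lambda^3=x^2(1+xe)$.

Hence $\Gamma$ has a branch with $x=t^3$, $\operatorname{ord}_ty=5$ and $\operatorname{ord}_tz=7$. This branch has degree three over the $x$-line, so it is the whole germ, and the germ is reduced.

The elements $y,x^2,z$ generate $t^5\mathbb C\{t\}$ over $\mathbb C\{x\}$. So the local ring of $\Gamma$ is $\mathbb C+\mathbb Ct^3+t^5\mathbb C\{t\}$, which is the local ring of $\Gamma_0$. Both germs have embedding dimension three, so the isomorphism extends to the ambient germs.

*Irreducibility and genus.* We have the resolution
$$0\to (L^{-3d})^{\oplus2}\to(L^{-2d})^{\oplus3}\to\mathcal I_\Gamma\to0.$$
Kodaira vanishing gives $H^1(\mathcal I_\Gamma)=0$, so $\Gamma$ is connected. It is unibranch at every point, hence irreducible. The resolution also gives
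$$\chi(\mathcal O_\Gamma)=-5d^3L^3+O(d^2).$$
The singularities of $\Gamma$ do not depend on $d$, so its geometric genus is positive for $d\gg0$. ∎

Let $\mathcal I^{(N)}$ denote the ideal of functions vanishing to order at least $N$ at the general points of a curve. On the local model, $g_*\mathcal O(-NE_0)=\mathcal I_{\Gamma_0}^{(N)}$. By Lemma 2.1(a) and (d), $Z_0$ is the blow-up of this ideal for sufficiently divisible $N$.

Fix such an $N$, and let $Z\to Y$ be the blow-up of $\mathcal I_\Gamma^{(N)}$. Then $Z$ is projective. It is the ordinary blow-up of $\Gamma$ away from the $p_i$, and it is analytically isomorphic to $Z_0$ near each $p_i$.

Let $X\to Z$ be the blow-up of the $2n$ singular points, and let $f\colon X\to Y$ be the composite. By §2, $X$ is smooth and projective and has the following properties.

**(P1)** The exceptional locus of $f$ is $f^{-1}(\Gamma)$. It consists of a prime divisor $E$ dominating $\Gamma$ and $2n$ pairwise disjoint divisors $F_i,G_i$ over the points $p_i$.

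**(P2)** Each $F_i$ and $G_i$ is a plane or a quadric cone, so every curve on it is ample. Contracting it to a point produces a singular point.

**(P3)** Each $F_i$ and $G_i$ meets $E$. Indeed, the curve $\widehat C_i\subset E$ meets both.

**(P4)** No irreducible curve contracted by $f$ is $K_X$-trivial. Such a curve is one of the following:

- a fibre over a smooth point of $\Gamma$, of $K_X$-degree $-1$;
- a curve in some $F_i$ or $G_i$, of negative degree;
- some $\widehat C_i$, of degree $+1$.

## 4. Proof of Theorem A

We use one standard fact: the fibres of a bimeromorphic morphism between compact complex manifolds are rationally chain connected. This holds by induction for a composite of blow-ups with smooth centres, and by Hironaka every such morphism is dominated by one of these.

Since $\Gamma$ has positive genus, we obtain:

$(*)$ *A morphism to $\Gamma$ is constant on any such fibre.*

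Suppose $f$ is factored as in the theorem. Let $h\colon X'\to X''$ be the first step that is not crepant. It exists because $f$ contracts divisors. It is a morphism, and its exceptional locus $D=\operatorname{Supp}K_{X'/X''}$ is a nonzero divisor.

Choose a compact manifold $W$ dominating all the $X_i$, with maps $p\colon W\to X$ and $q\colon W\to X'$.

**Step 1: $f\circ p$ maps $q^{-1}(D)$ into $\Gamma$.**

The divisors $K_{W/X_i}$ are nondecreasing in $i$, and $K_{W/X}=K_{W/X'}$. Therefore
$$q^*K_{X'/X''}=K_{W/X''}-K_{W/X'}\le K_{W/Y}-K_{W/X}=p^*K_{X/Y}.$$
Taking supports proves the claim.

**Step 2: $X'\dashrightarrow X$ is an open embedding near $D$.**

Let $d\in D$. By Step 1 and $(*)$, the map $f\circ p$ is constant on $q^{-1}(d)$. For a curve $\ell\subset q^{-1}(d)$, crepancy gives
$$K_X\cdot p_*\ell=K_{X'}\cdot q_*\ell=0.$$
By (P4), $p(\ell)$ is a point. Since $q^{-1}(d)$ is rationally chain connected, $p$ is constant on it.

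The graph of $X'\dashrightarrow X$ is therefore finite over a neighbourhood of $D$, so the map is a morphism there. Its Jacobian does not vanish, because the map is crepant. A bimeromorphic local isomorphism is an open embedding.

We identify a neighbourhood of $D$ with its image in $X$. By Step 1 and (P1), $D$ is a union of some of the divisors $E,F_i,G_i$.

**Step 3: $D$ contains $E$.**

Otherwise some $S\in\{F_i,G_i\}$ is a connected component of $D$. The fibres of $h|_S$ are positive-dimensional, and any two curves in $S$ meet. So $h(S)$ is a point, and $S$ is the whole fibre of $h$ over it. By (P2), this point is singular on $X''$. This is a contradiction.

**Step 4: $h$ contracts every $F_i$ and $G_i$.**

The nontrivial fibres of $h$ lie in $D$, and $f(D)\subset\Gamma$. By $(*)$, $f$ is constant on these fibres. Since $f(E)=\Gamma$, the image $h(E)$ is a curve.

Every curve in $E$ contracted by $f$ is also contracted by $h$. Otherwise it would map onto $h(E)$, and $f$ would be constant on $E$.

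Let $S\in\{F_i,G_i\}$. By (P3), $E\cap S$ contains a curve $\ell$, and we have just shown that $h$ contracts $\ell$. By (P2), a multiple of $\ell$ moves in a pencil on $S$ with no fixed component. The members of the pencil close to that multiple lie in the neighbourhood of Step 2, and $h$ maps them into a coordinate ball around $h(\ell)$. They are compact, so $h$ contracts them.

Thus $D$ contains infinitely many curves of the strict transform of $S$, and hence contains it.

So $h$ contracts all $2n+1$ divisors. A smooth blow-down contracts exactly one divisor, and a flop contracts none. This proves Theorem A. ∎

## 5. Proof of Theorem B

We use the following results.

**(R1) Toroidalization** [Cut, Theorem 1.1]. Let $X\to Y$ be a dominant morphism of smooth projective threefolds. There are composites of smooth blow-ups $\widetilde X\to X$ and $B\to Y$, and a simple normal crossing divisor $\Delta\subset B$, with the following property. The induced map $\widetilde X\to B$ is a morphism, the reduced preimage $\widetilde\Delta$ of $\Delta$ has simple normal crossings, and the morphism is toroidal for $\widetilde\Delta$ and $\Delta$.

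**(R2) Terminal toric singularities** (see [FSTU]). A terminal toric threefold singularity is either a quotient $\frac1r(1,a,r-a)$ with $\gcd(a,r)=1$, or an ordinary double point.

**(R3) Contractions to quotient points** [Kaw]. Suppose the centre of a terminal divisorial contraction contains a point $\frac1r(1,a,r-a)$ with $r>1$. Then the contraction is the weighted blow-up of that point with weights $\frac1r(1,a,r-a)$, called the *Kawamata blow-up*. It has discrepancy $1/r$, and it replaces the point by points of indices $a$ and $r-a$.

**(R4) Contractions to smooth points** [Kk]. A terminal divisorial contraction to a smooth point is a weighted blow-up with weights $(1,a,b)$, where $\gcd(a,b)=1$.

**(R5) The Chen–Hacon inequality** [CH, Theorem 3.1]. Let $C$ be the irreducible central curve of a non-Gorenstein terminal extremal neighbourhood. There is a divisorial extraction $U$ of discrepancy $1/r$ over some point of $C$ of index $r>1$, such that the strict transform satisfies $K_U\cdot C_U\le0$.

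By Hironaka's theorem we may assume that $X\to Y$ is a morphism. Apply (R1). It suffices to factor $\widetilde X\to B$.

### 5.1. Toroidal models

A *model* is a normal projective variety $V$ with a birational morphism $\pi\colon V\to B$, all of whose exceptional divisors have discrepancy $-1$ with respect to $(B,\Delta)$. A model is *good* if it is $\mathbb Q$-factorial and terminal.

Toroidality implies that $K_{\widetilde X}+\widetilde\Delta$ is the pullback of $K_B+\Delta$. So $\widetilde X$ is a good model.

*Every model is toric locally over $B$.* Choose coordinates at a point $b\in B$ in which $\Delta$ is a union of coordinate planes. The exceptional divisors whose centres contain $b$ are monomial valuations in these coordinates. Since $B$ is smooth, $V$ carries an exceptional divisor $N$ with $-N$ relatively ample, and
$$V=\operatorname{Proj}_B\bigoplus_{m\ge0}\pi_*\mathcal O_V(-mN).$$
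The ideals in this sum are monomial near $b$. So near $b$ the model is given by a subdivision of the octant, whose new rays correspond bijectively to those exceptional divisors.

In particular, the local relative Néron–Severi space is spanned by restrictions of global divisors. Two consequences follow. The fans of a good model are simplicial. An extremal contraction of a good model over $B$ is, locally over $B$, either an isomorphism or an extremal toric contraction.

By (R2), the singular points of a good model $V$ are cyclic quotient points. Define
$$\delta(V)=\sum_{P\in\operatorname{Sing}V}\bigl(\operatorname{index}(P)-1\bigr).$$
This is the depth of [CH].

A Kawamata blow-up of a good model is again a good model, and it lowers $\delta$ by one. Repeated Kawamata blow-ups produce a smooth projective model $V^c$, which does not depend on their order.

A *step* $V\dashrightarrow V'$ is a flop, a flip, or a $K$-negative divisorial contraction of an extremal ray over $B$. If $V$ is good, then so is $V'$.

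**Lemma 5.1.** *Every step starting from a good model is one of the following:*

1. *an Atiyah flop in the smooth locus;*
2. *a flip with $\delta(V')<\delta(V)$, whose flipping curves are disjoint and each contain a singular point;*
3. *the blow-up of a smooth curve in the smooth locus of $V'$;*
4. *a Kawamata blow-up;*
5. *a toric weighted blow-up of a smooth point, with weights $(1,a,b)$, where $a\le b$ and $\gcd(a,b)=1$.*

*Proof.* A small extremal toric contraction removes one wall $\langle v_1,v_2\rangle$ between two cones $\langle v_1,v_2,v_3\rangle$ and $\langle v_1,v_2,v_4\rangle$. The primitive generators satisfy a relation
$$a_1v_1+a_2v_2=a_3v_3+a_4v_4$$
with coprime positive integers $a_j$; see [Rei].

For a flop, the base of the contraction is terminal and its cone is not simplicial. By (R2) it is an ordinary double point. This gives case 1.

For a flip, $a_1+a_2<a_3+a_4$. The multiplicities of the two old cones are $ca_4$ and $ca_3$, and those of the two new cones are $ca_2$ and $ca_1$, for a common positive integer $c$. So $\delta$ drops. Since $a_3+a_4>2$, at least one old cone is singular. This gives case 2.

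Now consider a divisorial contraction. If its centre contains a singular point of $V'$, then (R3) gives case 4. If its centre is a smooth point, then (R4) gives case 5.

Otherwise the centre is a curve in the smooth locus. It is locally a toric curve, hence smooth. As $V$ is terminal, the exceptional divisor is the one obtained by blowing up this curve. A divisorial contraction is determined by its target and its exceptional valuation, so this gives case 3. ∎

### 5.2. The depth induction

**Proposition 5.2.** *For every step $V\dashrightarrow V'$ between good models, the map $V^c\dashrightarrow V'^c$ is a composite of smooth blow-downs and Atiyah flops between smooth projective models.*

*Proof.* In cases 1 and 3, and in case 5 with $b=1$, the step takes place in the smooth loci. It lifts unchanged to the canonical resolutions. In case 4 we have $V^c=V'^c$.

For case 2, and case 5 with $b\ge2$, we induct on $\delta(V)$. Let $V\to W$ be the extremal contraction; in case 5, $W=V'$.

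*Choice of a Kawamata blow-up.* We find a Kawamata blow-up $U\to V$, with exceptional divisor $T$, such that $-K_U$ is nef over $W$. Curves in $T$ are $K_U$-negative, so only the other curves need checking.

In case 2, apply (R5) to one flipping curve. By (R3), the extraction is a Kawamata blow-up. The other flipping curves are unaffected.

In case 5, let $w=e_1+ae_2+be_3$ be the exceptional ray. Blow up the point of index $b$, which corresponds to the cone $\langle e_1,e_2,w\rangle$. The two contracted invariant curves through this point have $K_V$-degrees
$$-\frac{a+b}{ab}\qquad\text{and}\qquad-\frac{a+b}{b}.$$
Their strict transforms have intersection number at most $1$ with $T$, so the blow-up increases each degree by at most $1/b$. Both degrees stay negative. The third invariant curve in the exceptional divisor is unaffected. Invariant curves generate the relative cone of curves, so $-K_U$ is ample over $W$.

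*The two-ray game* (compare [CH, Theorem 3.3]). We have $\rho(U/W)=2$. One extremal ray gives $U\to V$. The other is $K_U$-nonpositive. It can be $K_U$-trivial only in case 2, and then it is small.

Perform the step given by this second ray. Then continue the $K$-minimal model program over $W$ until the first divisorial contraction. Such a contraction must occur, because the minimal model $V'$ has fewer divisors than $U$. We obtain
$$U=U_0\dashrightarrow U_1\dashrightarrow\cdots\dashrightarrow U_k\longrightarrow V'',$$
where the dashed arrows are flips, except that the first may be a flop. By Lemma 5.1,
$$\delta(U_j)\le\delta(U)=\delta(V)-1\qquad\text{for all }j.$$
The induction hypothesis therefore applies to every arrow. Since $U^c=V^c$, the map $V^c\dashrightarrow V''^c$ has the required form.

We claim that $V''$ is not isomorphic to $V$ over $W$. Suppose it were. Then $U_k\to V$ would extract $T$, so $U_k\cong U$ over $W$. This is impossible in each case:

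- if $k=0$, we contracted the second ray and not the first;
- if a flip occurred, then $\delta(U_k)<\delta(U)$;
- if only a flop occurred, it is not an isomorphism.

*Case 2.* The morphism $V''\to W$ is small of relative Picard number one, and $K_W$ is not $\mathbb Q$-Cartier. So $K_{V''}$ is ample or anti-ample over $W$, which means that $V''$ is $V'$ or $V$. By the claim, $V''=V'$, and we are done.

*Case 5.* The morphism $V''\to V'$ has one exceptional divisor. By the claim, this divisor is $T$. Its ray is
$$v=\alpha e_1+\beta e_2+\gamma w,\qquad \alpha+\beta+\gamma=1+\tfrac1b,\qquad 0<\gamma\le1-\tfrac1b.$$
Write $|\cdot|$ for the sum of the coordinates in the basis $e_1,e_2,e_3$. Then
$$|v|=1+\tfrac1b+\gamma(a+b)<1+a+b=|w|.$$
The multiplicities of the three cones of a weighted blow-up are its weights. Hence
$$\delta(V'')=\delta(V')+|v|-3<\delta(V')+|w|-3=\delta(V).$$
The induction hypothesis applies to the step $V''\to V'$, which completes the proof. ∎

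Finally, run the $K_{\widetilde X}$-minimal model program over $B$. It ends with $B$, because $B$ is smooth. Apply Proposition 5.2 to each step. Since $\widetilde X^c=\widetilde X$ and $B^c=B$, this factors $\widetilde X\to B$ into smooth blow-downs and Atiyah flops of smooth projective varieties over $B$. Composing with the smooth blow-downs $B\to Y$ proves Theorem B. ∎

## References

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).

[CH] J. A. Chen, C. D. Hacon, *Factoring 3-fold flips and divisorial contractions to curves*, J. Reine Angew. Math. 657 (2011); arXiv:0910.4209.

[Che] H.-K. Chen, *Minimal resolutions of threefolds*, arXiv:2304.08760.

[Cut] S. D. Cutkosky, *Toroidalization of dominant morphisms of 3-folds*, Mem. Amer. Math. Soc. 190 (2007), no. 890.

[Duc] T. Ducat, *Divisorial extractions from singular curves in smooth 3-folds*, Internat. J. Math. 27 (2016).

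[FSTU] O. Fujino, H. Sato, Y. Takano, H. Uehara, *Three-dimensional terminal toric flips*, Cent. Eur. J. Math. 7 (2009).

[Kaw] Y. Kawamata, *Divisorial contractions to 3-dimensional terminal quotient singularities*, in Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.

[Kk] M. Kawakita, *Divisorial contractions in dimension three which contract divisors to smooth points*, Invent. Math. 145 (2001).

[KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.

[PR] Y. Prokhorov, M. Reid, *On $\mathbb Q$-Fano 3-folds of Fano index 2*, Adv. Stud. Pure Math. 70 (2016).

[Rei] M. Reid, *Decomposition of toric morphisms*, in Arithmetic and geometry II, Birkhäuser, 1983.

[Xie] L. Xie, *Decompositions of birational toric morphism between threefolds*, arXiv:2610.36802.
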